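\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[defi]{Remark}
\newtheorem{example}[defi]{Example}
\newtheorem{construction}[defi]{Construction}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\Sigma}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
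\newcommand{\F}{\mathbb{F}}
\newcommand{\ba}{{\boldsymbol{\alpha}}}

\begin{document}

\title{Basic Orders for Arbitrary Blocks of $\Z_p\Sym_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct a basic order for every block of $\Z_p\Sym_n$, for all primes and all defects, by a recursion
along the partitions with the given core. The recursion is driven by hook lengths and the Mullineux map.
It produces generators in a direct sum of matrix rings, and the decomposition matrix is part of its output.
\end{abstract}

\section{Introduction and Outline}

Eisele \cite{Eisele} gave generators for the basic orders of the defect two blocks of $\Z_p\Sym_n$, extending
Nebe's work \cite{Nebe} on the principal block of $\Z_p\Sym_{2p}$. Both use Plesken's method \cite{Plesken}.
They start from the decomposition matrix, and they need its entries to be at most one.
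In higher defect there are descriptions for small $n$ (see \cite{Kuenzer,NebeEx}) and for
RoCK blocks of abelian defect \cite{CK}. Over a field, RoCK blocks of any defect are described
in \cite{EK}, which by \cite{CR} determines all blocks up to derived equivalence.
We know of no counterpart to Eisele's theorem for general blocks, even in defect three.

In this paper we treat all blocks. Let $p$ be any prime, and let $B$ be the block of $\Z_p\Sym_n$ with core $\kappa$ and
weight $w$. Our main result, Theorem~\ref{thm_main}, describes a basic order of $B$ inside a direct sum of matrix rings,
both by a triangular system of congruences and by a $\Z_p$-basis. The coefficients come from a recursion with
one step for each partition of core $\kappa$ and weight at most $w$. About these partitions we need to know only
their lexicographic order, their hook products, their decomposition $\rho+p\gamma$ with $\rho$ restricted, and the Mullineux map.
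If $w<p$, the recursion manipulates lattices for the groups $\Sym_k$ with $k\leq w$, whose orders are prime to $p$.
If $w\geq p$, their group rings are replaced by explicit orders $\cT_k$, $k\leq w$, which depend on $p$ and $k$ alone.
No information on the decomposition numbers or the quiver of $B$ is used beyond unitriangularity. Instead, the recursion yields
the decomposition numbers and the Jantzen--Schaper layers (Corollary~\ref{cor_decomp}), and its size is bounded in terms of $p$ and $w$,
however large $n$ is (Corollary~\ref{cor_finite}).
The generality has a price. Our generators are given recursively and are not a minimal set, whereas those of \cite{Eisele}
are given by a closed formula once the decomposition matrix is known.

As in \cite{Plesken,Nebe,Eisele}, the main tool is self-duality. Suppose that $S^\lambda$ is the lexicographically smallest constituent of some projective
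indecomposable lattice. Then the trace form on the greater components determines how the component $\lambda$ is
glued to them. This happens only for restricted $\lambda$. The Schur algebra has a suitable projective for every $\lambda$, but it is
not self-dual. We overcome this by forming the Schur algebra $\cT_n$ of matrices over the \emph{Witt vectors}. It has the same simple modules as the Schur algebra,
and it is self-dual (Theorem~\ref{thm_selfdual}). Its additional components belong to partitions of smaller weight, so that they are available by induction.

The self-duality rests on the classical Artin--Hasse pairing of Witt vectors (cf.\ \cite[III.4]{Demazure}).
Symmetric algebras of a different kind are built from Schur algebras by Turner's doubles (see \cite{EK}).
The idea of building indecomposable objects stalk by stalk through projective covers is taken from Braden and MacPherson \cite{BM}.
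Fiebig \cite{Fiebig} constructs tilting modules by an induction over their weight spaces; the size of those is not bounded in terms of $p$ and $w$.

\begin{remark}[Known facts]\label{facts_sym}
Besides the hook formula and the description of blocks by cores, we use the following facts about $\Sym_n$.
\begin{enumerate}
\item[(i)] For $p$-regular $\mu$ we have $[S^\mu:D^\mu]=1$, and $[S^\lambda:D^\mu]=0$ if $\lambda$ is lexicographically
greater than $\mu$ (see \cite[\S12]{James}).
\item[(ii)] The elements of $\Z_p\Sym_n$ that annihilate $S^\eta$ for all $\eta$ lexicographically greater than $\lambda$ form the
ideal generated by the signed column sums of the tableaux of the remaining shapes. This follows from Murphy's basis \cite{Murphy}.
The signed column sum of a $\lambda$-tableau $t$ acts on $S^\lambda$ as $u\mapsto (u,e_t)e_t$, where $e_t$ is the polytabloid (see \cite[\S4]{James}).
We need this only for the Jantzen--Schaper layers.
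\end{enumerate}
\end{remark}

\section{Notation}

We write $\OO=\Z_p$ and $K=\Q_p$, and $\nu_p$ is the $p$-adic valuation. All modules are finitely generated.
Specht modules $S^\lambda$ and simple modules $D^\mu$ are labelled as in \cite{James}. The transpose of $\lambda$ is $\lambda^\top$,
and the Mullineux map is defined by $D^{\mu^M}\cong D^\mu\otimes\sign$. We let $h_\lambda$ be the product of the hook lengths of $\lambda$,
so that $h_\lambda^{-1}=\dim S^\lambda/|\lambda|!$. The symbol $>$ denotes the lexicographic order on partitions of the same size.

\begin{defi}
\begin{enumerate}
\item[(i)] We order the set of all partitions totally by putting $\eta\prec\lambda$ if $|\eta|<|\lambda|$, or if $|\eta|=|\lambda|$ and $\eta>\lambda$.
\item[(ii)] A partition $\lambda$ is \emph{$n$-admissible} if $n=|\lambda|+pk$ for an integer $k\geq0$. We call $k$ its \emph{depth}.
\item[(iii)] A partition $\rho$ is \emph{restricted} if $\rho^\top$ is $p$-regular. Every partition is uniquely of the form
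$\nu=\rho+p\gamma$ with $\rho$ restricted and $\gamma$ a partition. We put
\[
\nu^\flat:=(\rho^\top)^M,\qquad \gamma(\nu):=\gamma .
\]
\end{enumerate}
\end{defi}

Thus $\nu\mapsto(\nu^\flat,\gamma(\nu))$ is a bijection from the set of partitions to the set of pairs consisting of a $p$-regular partition and
an arbitrary partition.

\section{Some Facts about Schur Algebras and Witt Vectors}

For $a,b\geq0$ let $\cS_d(a,b)$ be the $\OO$-dual of $\OO[g]_d$, the module of homogeneous polynomials of degree $d$ in the entries of
an $a\times b$ matrix $g$. Matrix multiplication induces products $\cS_d(a,b)\times\cS_d(b,c)\to\cS_d(a,c)$, and $\cS_d(a,a)$ is the usual Schur algebra.
We write $\xi_\omega$ for the weight idempotents and put $\xi=\xi_{(1^d)}\in\cS_d(d,d)$.

\begin{remark}\label{facts_schur}
The following can be found in \cite{Green}, unless another source is given.
\begin{enumerate}
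\item[(i)] We have $K\otimes\cS_d(a,b)=\bigoplus_{|\lambda|=d}\Hom_K(V_\lambda(b),V_\lambda(a))$. Here $V_\lambda(a)$ is the
irreducible $\mathrm{GL}_a(K)$-module of highest weight $\lambda$, or zero if $\lambda$ has more than $a$ parts.
The characters satisfy $(\Tr g)^d/d!=\sum_{|\lambda|=d}h_\lambda^{-1}\Tr(g,V_\lambda(a))$.
The space $\xi_\lambda V_\lambda(d)$ is a line $Kv_\lambda$, and $\xi_\lambda V_\eta(d)=0$ for $\eta<\lambda$.
\item[(ii)] The Weyl lattice and the dual Weyl lattice in $V_\lambda$ are
\begin{equation}\label{eq_weyl}
\Delta_\lambda(a)=\cS_d(a,d)v_\lambda,\qquad
\nabla_\lambda(a)=\{u\in V_\lambda(a)\mid \xi_\lambda\cS_d(d,a)u\subseteq\OO v_\lambda\}.
\end{equation}
The elements of $\cS_d(a,b)$ that vanish on $V_\eta$ for all $\eta<\lambda$ induce on $V_\lambda$ exactly the maps in
$\Hom_\OO(\nabla_\lambda(b),\Delta_\lambda(a))$. This is the quasi-hereditary structure given by the codeterminant basis \cite{GreenComb}.
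\item[(iii)] The simple $\cS_d$-modules are the heads $L_\nu$ of the $\Delta_\nu$ with $|\nu|=d$. They are absolutely simple over $\F_p$.
For restricted $\rho$, Steinberg's theorem says that $L_{\rho+p\gamma}$ is the tensor product of $L_\rho$ with the Frobenius twist of $L_\gamma$
(see \cite[II.3.16--17]{Jantzen}).
\item[(iv)] We have $\xi\cS_d(d,d)\xi\cong\OO\Sym_d$ and $\xi V_\lambda(d)\cong S^\lambda_K$. The module $\xi L_\nu(d)$ is $D^{\nu^\flat}$ if $\nu$ is
restricted, and zero otherwise.
\end{enumerate}
\end{remark}

\begin{remark}\label{facts_witt}
Let $W$ be the ring scheme of $p$-typical Witt vectors over $\OO$ (see \cite[Chapter III]{Demazure} and \cite{Hazewinkel}).
Its coordinate ring is $\OO[z_0,z_1,\ldots]$, which we grade by $\deg z_i=p^i$. The ghost components
\[
z^{(j)}=z_0^{p^j}+pz_1^{p^{j-1}}+\dots+p^jz_j\qquad(j\geq0)
\]
are ring homomorphisms, and over $K$ they form another system of coordinates. There is a ring endomorphism $F$ of $W$, defined over $\OO$, with
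$(Fz)^{(j)}=z^{(j+1)}$. Finally,
\begin{equation}\label{eq_AH}
\exp\Big(\sum_{j\geq0}z^{(j)}/p^j\Big)=\prod_{i\geq0}E(z_i),
\end{equation}
where the Artin--Hasse series $E(u)=\exp(\sum_j u^{p^j}/p^j)$ has coefficients in $\OO$.
\end{remark}

\section{A Self-Dual Cover of the Schur Algebra}

\begin{defi}
Let $A(a,b)=\bigoplus_nA_n(a,b)$ be the graded coordinate ring of the scheme of $a\times b$ matrices over $W$, and put
\[
\cT_n(a,b):=\Hom_\OO(A_n(a,b),\OO).
\]
Matrix multiplication induces products $\cT_n(a,b)\times\cT_n(b,c)\to\cT_n(a,c)$. They make $\cT_n$ an $\OO$-linear category with objects $0,1,2,\ldots$.
\end{defi}

A matrix $g$ over $W$ has ghost matrices $g^{(0)},g^{(1)},\ldots$, and $(gg')^{(j)}=g^{(j)}g'^{(j)}$. This shows that the
comultiplication maps $A_n$ into $A_n\otimes A_n$, as the definition requires. Since $\OO[g^{(0)}]$ is a direct summand of $A(a,b)$, restriction gives
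a surjection $\cT_n\to\cS_n$. We use it to regard $\cS_n$-modules as $\cT_n$-modules.

A left module $M$ is a family of $\OO$-modules $M(a)$ with actions $\cT_n(a,b)\times M(b)\to M(a)$, and right modules are defined likewise.
The ring $A(a,b)$ is multigraded by row degrees and column degrees, so the identity of $\cT_n(a,a)$ is a sum of weight idempotents $\xi_\omega$.
Up to isomorphism, $\xi_\omega\cT_n(a,-)$ depends only on the non-zero parts of $\omega$, and there are at most $n$ of these. Hence modules for $\cT_n$ are
equivalent to modules for the order $\cT_n(n,n)$. In particular, $\cT_0$-modules are just $\OO$-modules.

Let $\cP_n$ be the category of projective right $\cT_n$-modules. For a right module $Z$ and a left module $M$ we write
$\langle Z,M\rangle=Z\otimes_{\cT_n}M$. For the representable modules we have
\[
\langle\cT_n(a,-),M\rangle=M(a),\qquad \Hom(\cT_n(b,-),\cT_n(a,-))=\cT_n(a,b).
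\]
Multiplication in $A(a,b)$ makes $(M\otimes N)(a)=M(a)\otimes_\OO N(a)$ a module, whose degree is the sum of the degrees of $M$ and $N$.
Pulling back along $F$ turns a $\cT_k$-module $N$ into a $\cT_{pk}$-module $N^F$. As $A(a,l+m)=A(a,l)\otimes A(a,m)$, we have
\begin{equation}\label{eq_exp}
\cT_k(-,l+m)=\bigoplus_{j=0}^k\cT_{k-j}(-,l)\otimes\cT_j(-,m).
\end{equation}

In ghost coordinates we see that $K\otimes\cT_n$ is split semisimple. Its simple modules are
\[
V_\ba=V_{\alpha^0}\otimes V_{\alpha^1}^F\otimes V_{\alpha^2}^{F^2}\otimes\cdots,
\]
where $\ba=(\alpha^0,\alpha^1,\ldots)$ runs over the sequences of partitions with $\sum_jp^j|\alpha^j|=n$. Grouping them according to $\lambda=\alpha^0$ gives
\begin{equation}\label{eq_comp}
K\otimes\cT_n(a,b)=\bigoplus_{\lambda}\Hom_K(V_\lambda(b),V_\lambda(a))\otimes_\OO\cT_k(a,b).
\end{equation}
Here $\lambda$ runs over the $n$-admissible partitions and $k$ is the depth of $\lambda$. We write $x_\lambda$ for the $\lambda$-component of an element $x$.

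\begin{lemma}\label{lemma_simple}
\begin{enumerate}
\item[(i)] The simple left $\cT_n$-modules are the $L_\nu$ with $|\nu|=n$, and $L_{\rho+p\gamma}\cong L_\rho\otimes L_\gamma^F$ for restricted $\rho$.
\item[(ii)] We have $\xi\cT_n(n,n)\xi\cong\OO\Sym_n$, and the $\lambda$-component of $\xi$ is zero if $|\lambda|<n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Every simple module is a composition factor of the reduction modulo $p$ of one of the lattices
$\Delta_{\alpha^0}\otimes\Delta_{\alpha^1}^F\otimes\cdots$. Their matrix coefficients are integral polynomials in the entries of the $g^{(j)}$.
Since $z^{(j)}\equiv z_0^{p^j}$ modulo $p$, the reductions are $\cS_n$-modules. The same congruence shows that $L_\gamma^F$ is the
usual Frobenius twist of $L_\gamma$. Now use Remark~\ref{facts_schur}(iii).

(ii) A polynomial of degree one in each row involves only the entries of $g^{(0)}$. Now use Remark~\ref{facts_schur}(iv).
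\end{proof}

\begin{defi}
Let $P_\nu\in\cP_{|\nu|}$ be the indecomposable projective module with $\langle P_\nu,L_\nu\rangle\neq0$.
For $Z\in\cP_n$ and an $n$-admissible $\lambda$ of depth $k$, the \emph{stalk} $Z_\lambda$ is the right $\cT_k$-module
\[
Z_\lambda(m):=\langle Z,\Delta_\lambda\otimes\cT_k(-,m)^F\rangle .
\]
\end{defi}

The stalk of $\cT_n(a,-)$ is $\Delta_\lambda(a)\otimes\cT_k(a,-)$, and the map of stalks induced by $x\in\cT_n(a,b)$ is $x_\lambda$. By additivity,
$Z_\lambda$ is always projective, and for every left $\cT_k$-module $N$ we have
\begin{equation}\label{eq_stalk}
\langle Z_\lambda,N\rangle=\langle Z,\Delta_\lambda\otimes N^F\rangle .
\end{equation}

\begin{defi}
For an endomorphism $x$ of $Z\in\cP_k$ let $\Tr_\ba(x)$ be its trace on $\langle Z,V_\ba\rangle$. Put
\[
\tau_k(x):=\sum_\ba\frac{\Tr_\ba(x)}{\prod_jp^{j|\alpha^j|}h_{\alpha^j}},\qquad
t_k(x):=\sum_\ba\frac{\Tr_\ba(x)}{\prod_jp^{(j+1)|\alpha^j|}h_{\alpha^j}}.
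\]
\end{defi}

Note that $t_0$ is the ordinary trace. Splitting off $\lambda=\alpha^0$ as in (\ref{eq_comp}) gives
\begin{equation}\label{eq_tau}
\tau_n(x)=\sum_\lambda h_\lambda^{-1}\,t_k(x_\lambda).
\end{equation}

\begin{theorem}\label{thm_selfdual}
The map $(x,y)\mapsto\tau_n(xy)$ is a perfect pairing $\cT_n(a,b)\times\cT_n(b,a)\to\OO$.
\end{theorem}
\begin{proof}
By Remark~\ref{facts_schur}(i), $\tau_n$ is evaluation at the degree $n$ part of $\exp(\sum_j\Tr g^{(j)}/p^j)$.
So the pairing is evaluation at the part of bidegree $(n,n)$ of
\[
\exp\Big(\sum_j\Tr(g^{(j)}g'^{(j)})/p^j\Big)=\prod_{r,s}C(g_{rs},g'_{sr}),
\quad\text{where } C(z,z')=\exp\Big(\sum_jz^{(j)}z'^{(j)}/p^j\Big).
\]
Its Gram matrix is therefore a direct sum of Kronecker products of the coefficient matrices of the parts $C_q$ of $C$ of bidegree $(q,q)$.
It suffices to show that each of these matrices is invertible over $\OO$. They are integral, by (\ref{eq_AH}) applied to the Witt product $zz'$.

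To compute the determinant, let $m=(m_0,m_1,\ldots)$ run over the sequences of non-negative integers with $\sum_jp^jm_j=q$. We have
\[
C_q=\sum_m\prod_j\frac{(z^{(j)})^{m_j}(z'^{(j)})^{m_j}}{p^{jm_j}\,m_j!}.
\]
The transition matrix from the monomials $\prod_jz_j^{m_j}$ to the $\prod_j(z^{(j)})^{m_j}$ is triangular with diagonal entries $\prod_jp^{jm_j}$.
Hence the determinant has valuation
\begin{equation}\label{eq_val}
\sum_m\sum_j\big(jm_j-\nu_p(m_j!)\big).
\end{equation}
Let $N(q)$ be the number of sequences $m$, with $N(q)=0$ for $q<0$. For $i\geq0$, the number of $m$ with $m_j\geq rp^i$ is $N(q-rp^{i+j})$. So
\[
\sum_m\lfloor m_j/p^i\rfloor=\sum_{r\geq1}N(q-rp^{i+j})=:c_{i+j}
\]
depends only on $i+j$. By Legendre's formula, (\ref{eq_val}) equals $\sum_jjc_j-\sum_{j\geq0}\sum_{i\geq1}c_{i+j}=0$.
\end{proof}

Next we determine how deeply each component is amalgamated with the preceding ones.

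\begin{theorem}\label{thm_section}
Let $\lambda$ be $n$-admissible of depth $k$. Then
\[
\{x_\lambda\mid x\in\cT_n(a,b),\ x_\eta=0\text{ for all }\eta\prec\lambda\}
=\Hom_\OO(\Delta_\lambda(b),h_\lambda\nabla_\lambda(a))\otimes\cT_k(a,b).
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{thm_selfdual}, $x\mapsto\tau_n(x\,\cdot)$ is a bijection $\iota:\cT_n(a,b)\to A_n(b,a)$. We decompose $K\otimes A_n(b,a)$ dually to (\ref{eq_comp}),
so that $\iota$ respects components. Let $A'_k$ be the image of $A_k(b,a)$ under the substitution
\[
\sigma:\ g^{(j)}\mapsto g^{(j+1)}/p\qquad(j\geq0).
\]
By (\ref{eq_tau}), $\iota$ sends an element $u\otimes y$ of the $\lambda$-component to $h_\lambda^{-1}\Tr(u\,\cdot)\otimes t_k(y\,\cdot)$.
The first factor is a polynomial in $g^{(0)}$. The second is a polynomial in $g^{(1)},g^{(2)},\ldots$, and it equals $\sigma(\tau_k(y\,\cdot))$ by the
definitions of $\tau_k$ and $t_k$. By Theorem~\ref{thm_selfdual} it runs through $A'_k$ as $y$ runs through $\cT_k(a,b)$. So we have to show that
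the elements of $A_n(b,a)$ without components $\eta\prec\lambda$ have as their $\lambda$-components exactly the elements of
\begin{equation}\label{eq_target}
\{\Tr(u\,\cdot)\mid u\in\Hom_\OO(\Delta_\lambda(b),\nabla_\lambda(a))\}\otimes A'_k .
\end{equation}

Put $d=|\lambda|$. A polynomial has no components $\eta$ with $|\eta|<d$ if and only if all its terms have degree at least $d$ in $g^{(0)}$.
As $z^{(0)}=z_0$, this condition is the same in ghost coordinates and in Witt coordinates. Setting $z_0=0$ turns $z^{(j+1)}$ into
$p$ times the $j$-th ghost component of $(z_1,z_2,\ldots)$. Thus, in ghost coordinates, $z_{i+1}\equiv\sigma(z_i)$ modulo $z^{(0)}$.
Applying this to monomials in the Witt coordinates, we find that the elements of $A_n(b,a)$ satisfying the condition have as their parts of degree $d$ in $g^{(0)}$
exactly the elements of $\OO[g^{(0)}]_d\otimes A'_k$.

Since $A'_k$ is $\OO$-free, it remains to find the $\lambda$-components of the elements of $\OO[g^{(0)}]_d$ without components $\eta>\lambda$.
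Dualizing exchanges intersections and projections. So these $\lambda$-components form the lattice dual to
\[
\{x_\lambda\mid x\in\cS_d(b,a),\ x_\eta=0\text{ for all }\eta<\lambda\}=\Hom_\OO(\nabla_\lambda(a),\Delta_\lambda(b)),
\]
see Remark~\ref{facts_schur}(ii). The dual of this lattice under the trace form is $\Hom_\OO(\Delta_\lambda(b),\nabla_\lambda(a))$, which gives (\ref{eq_target}).
\end{proof}

The case $k=0$ shows that $h_\lambda\nabla_\lambda\subseteq\Delta_\lambda$, because $\cT_{|\lambda|}$ preserves $\Delta_\lambda$. We put
\[
Q_\lambda:=\Delta_\lambda/h_\lambda\nabla_\lambda,\qquad
U_\lambda:=\ker\big(\Delta_\lambda/p\Delta_\lambda\to Q_\lambda/pQ_\lambda\big).
\]

\begin{lemma}\label{lemma_U}
If $\lambda$ is $p$-regular, then $U_\lambda\cong L_\rho$, where $\rho$ is the restricted partition with $\rho^\flat=\lambda$. Otherwise $U_\lambda=0$.
\end{lemma}
\begin{proof}
Let $|\nu|=|\lambda|=d$. We first locate the $\prec$-first non-zero stalk of $P_\nu$. If $\nu=\rho+p\gamma$ with $\rho$ restricted and $\gamma\neq\emptyset$, then $L_\nu$ is a
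quotient of $\Delta_\rho\otimes L_\gamma^F$. So $(P_\nu)_\rho\neq0$ by (\ref{eq_stalk}), and the first non-zero stalk is at a partition of size less than $d$.
If $\nu$ is restricted, then $P_\nu$ is a summand of $\xi\cT_d(d,-)$. By Lemma~\ref{lemma_simple}(ii) its non-zero stalks are at partitions $\eta$ of $d$, and there they have
rank $[S^\eta:D^{\nu^\flat}]$. So the first one is at $\nu^\flat$.

Now write $P_\nu=e\cT_d(d,-)$ with a primitive idempotent $e$, and put $R=e\cT_d(d,d)e$, $M=e\Delta_\lambda(d)$ and $M'=h_\lambda e\nabla_\lambda(d)$.
The multiplicity of $L_\nu$ in $U_\lambda$ is the dimension of $(M'+pM)/pM$.

Suppose that it is positive. Then $\Hom_\OO(M,M')$ contains an idempotent endomorphism $u$ of $M$ of rank one. By Theorem~\ref{thm_section} there is an $x\in R$
with $x_\lambda=u$ and $x_\eta=0$ for all $\eta\prec\lambda$. No power of $x$ lies in $pR$, and $R$ is local, so $x$ is a unit.
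Hence $M$ has rank one, the multiplicity is one, and the first non-zero stalk of $P_\nu$ is at $\lambda$. This forces $\nu$ to be restricted with $\nu^\flat=\lambda$.

Conversely, let $\nu$ be restricted with $\nu^\flat=\lambda$. Then Theorem~\ref{thm_section} applies to $x=e$ and gives $M'=M\neq0$.
\end{proof}

\section{Amalgamated Systems}

In this section we rebuild $\cP_n$ from its stalks. The construction will not refer to the lattices $\Delta_\lambda$.
Different degrees are linked by the following analogue of restriction from $\Sym_k$ to $\Sym_{k-j}\times\Sym_j$.

\begin{defi}
Forming block diagonal matrices induces maps
$\cT_{k-j}(a,b)\otimes\cT_j(m,m')\to\cT_k(a+m,b+m')$, which are compatible with products.
For a right $\cT_k$-module $Z$ and $0\leq j\leq k$, let $(\partial^j_mZ)(b)$ be the direct summand of $Z(b+m)$ cut out by the identity of
$\cT_{k-j}(b,b)\otimes\cT_j(m,m)$. The right $\cT_{k-j}$-module $\partial^j_mZ$ is called a \emph{shift} of $Z$.
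\end{defi}

The functors $\partial^j_m$ are exact, and they preserve projectives by (\ref{eq_exp}). The definition also gives the following.
\begin{enumerate}
\item[(S1)] Elements of $\cT_j(m,m')$ act as natural transformations $\partial^j_m\to\partial^j_{m'}$, and this is an $\OO$-linear right action of $\cT_j$.
\item[(S2)] $\partial^i_l\partial^j_m$ is the direct summand of $\partial^{i+j}_{l+m}$ cut out by the identity of $\cT_i(l,l)\otimes\cT_j(m,m)$,
compatibly with the actions of $\cT_i$ and $\cT_j$.
\end{enumerate}

\begin{construction}\label{constr}
By induction on a finite initial segment $I$ of the order $\prec$, we define the following for all $n$ at once:
\begin{itemize}
\item an $\OO$-linear category $\cC_n(I)$, whose objects are called \emph{systems} of degree $n$ on $I$;
\item functors $\partial^j_m:\cC_n(I)\to\cC_{n-pj}(I)$ satisfying (S1) and (S2);
\item a system $Y^\nu\in\cC_{|\nu|}(I)$ for every partition $\nu$.
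\end{itemize}
A system $X$ of degree $n$ has a stalk $X_\eta\in\cP_k$ for each $n$-admissible $\eta\in I$ of depth $k$. A morphism $x$ is a family of homomorphisms $x_\eta$ of stalks,
subject to conditions, and the shifts act stalk by stalk. For an endomorphism $x$ we put
\[
\tau(x):=\sum_{\eta\in I}h_\eta^{-1}\,t_k(x_\eta),
\]
the sum being over the admissible $\eta$. For $I=\emptyset$ everything is zero.
We pass from $I=\{\eta\mid\eta\prec\lambda\}$ to $I^+=I\cup\{\lambda\}$ in three steps.

\emph{Step 1: the glue.} For $X\in\cC_{|\lambda|}(I)$ define the finite $\OO$-module
\begin{equation}\label{eq_gamma}
\Gamma_\lambda(X):=\frac{\Hom(Y^\lambda,X)}{\{f\mid\tau(gf)\in\OO\text{ for all }g\in\Hom(X,Y^\lambda)\}}.
\end{equation}
This is an $\OO$-linear functor of $X$. For $X\in\cC_n(I)$ with $n=|\lambda|+pk$, property (S1) makes
\[
(G_\lambda X)(m):=\Gamma_\lambda(\partial^k_mX)
\]
a right $\cT_k$-module, again functorially in $X$. For $k=0$ it is just $\Gamma_\lambda(X)$.

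\emph{Step 2: systems on $I^+$.} If $\lambda$ is not $n$-admissible, then $\cC_n(I^+):=\cC_n(I)$. Otherwise let $k$ be its depth. An object of $\cC_n(I^+)$ consists of
an object $X\in\cC_n(I)$, a stalk $X_\lambda\in\cP_k$ and a surjective homomorphism
\[
\pi:X_\lambda\to G_\lambda X .
\]
A morphism from $(X,X_\lambda,\pi)$ to $(X',X'_\lambda,\pi')$ consists of $x:X\to X'$ and $x_\lambda:X_\lambda\to X'_\lambda$ such that
\begin{equation}\label{eq_morph}
\pi'\circ x_\lambda=G_\lambda(x)\circ\pi .
\end{equation}
By (S2) and the additivity of $\Gamma_\lambda$ we have $G_\lambda\partial^j_mX=\partial^j_mG_\lambda X$ for $j\leq k$. So we may define the shift of $(X,X_\lambda,\pi)$ to be
$(\partial^j_mX,\partial^j_mX_\lambda,\partial^j_m\pi)$. For $j>k$ it is just $\partial^j_mX$. Since $\pi$ is $\cT_k$-linear, the maps in (S1) and (S2) satisfy (\ref{eq_morph}).
Hence both properties persist.

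\emph{Step 3: the systems $Y^\nu$.} Let $\lambda$ be $|\nu|$-admissible. If $\lambda\neq\nu^\flat$, extend $Y^\nu$ by choosing $\pi:Y^\nu_\lambda\to G_\lambda Y^\nu$ to be a projective cover.
If $\lambda=\nu^\flat$, then all earlier stalks of $Y^\nu$ are zero, and we put $Y^\nu_\lambda:=P_{\gamma(\nu)}$ and $\pi=0$.

We write $\cC_n$ for $\cC_n(I)$ once $I$ contains all partitions of $n$.
\end{construction}

\begin{remark}[Abelian defect]
If $k<p$, then $\cT_k=\cS_k$, and $Z\mapsto Z(k)\xi$ identifies $\cT_k$-modules with $\OO\Sym_k$-modules.
This covers all stalks needed for a block of weight $w<p$. A stalk of depth $k$ is then an $\OO\Sym_k$-lattice, $P_\gamma$ is the Specht lattice $S^\gamma_\OO$, and
$t_k$ is the ordinary trace divided by $p^kk!$. To obtain $G_\lambda X$, restrict each stalk of $X$ from $\Sym_j$ to $\Sym_{j-k}\times\Sym_k$, apply $\Gamma_\lambda$, and retain the action of $\Sym_k$.
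\end{remark}

\begin{theorem}\label{thm_systems}
For every $n$ there is a fully faithful $\OO$-linear functor $\Phi:\cP_n\to\cC_n$ such that $\Phi Z$ has the stalks $Z_\lambda$, and $\Phi P_\nu\cong Y^\nu$ for all partitions $\nu$ of $n$.
\end{theorem}
\begin{proof}
We first need the counterpart of the shifts in $\cP_n$. For $Z\in\cP_n$ and $pj\leq n$ put
\[
(D^j_mZ)(b):=\langle Z,\cT_{n-pj}(-,b)\otimes\cT_j(-,m)^F\rangle .
\]
This sends $\cT_n(a,-)$ to $\cT_{n-pj}(a,-)\otimes\cT_j(a,m)$. Hence $D^j_mZ\in\cP_{n-pj}$, and $\langle D^j_mZ,M\rangle=\langle Z,M\otimes\cT_j(-,m)^F\rangle$ for every left module $M$.
By (\ref{eq_exp}), the functors $D^j_m$ satisfy (S1) and (S2), and we have natural identifications
\begin{equation}\label{eq_D}
(D^j_mZ)_\eta(l)=\big\langle Z,\Delta_\eta\otimes(\cT_{k-j}(-,l)\otimes\cT_j(-,m))^F\big\rangle=(\partial^j_mZ_\eta)(l)
\end{equation}
for $\eta$ of depth $k\geq j$. They are compatible with (S1) and (S2).

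By induction on $I$ we now construct, for all $n$, functors $\Phi_I:\cP_n\to\cC_n(I)$ which take stalks and have the following properties.
\begin{enumerate}
\item[(a)] The identifications (\ref{eq_D}) are isomorphisms of systems $\Phi_ID^j_mZ\cong\partial^j_m\Phi_IZ$.
\item[(b)] $\Phi_I$ is full.
\item[(c)] $\Phi_IP_\nu\cong Y^\nu$ for all $\nu$.
\end{enumerate}
This proves the theorem, since the final functor is faithful by (\ref{eq_comp}). There is nothing to do for $I=\emptyset$. Assume the claim for $I=\{\eta\mid\eta\prec\lambda\}$, and put $d=|\lambda|$.

\emph{Identifying the glue.} As $\xi_\lambda V_\lambda(d)$ is a line, $\xi_\lambda\in\cT_d(d,d)$ has a primitive summand $e$ which acts on $V_\lambda(d)$ as $\xi_\lambda$ does.
Then $P_\lambda=e\cT_d(d,-)$. Its stalk at $\lambda$ is $\OO v_\lambda$, and its stalks at all $\eta\succ\lambda$ vanish, by Remark~\ref{facts_schur}(i).
Let $Z\in\cP_d$. The two formulas in (\ref{eq_weyl}) say the following for representable $Z$, and hence for all $Z$:
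\begin{itemize}
\item the map $\Hom(P_\lambda,Z)\to\langle Z,\Delta_\lambda\rangle$, $f\mapsto f_\lambda(v_\lambda)$, is surjective;
\item a vector $u\in\langle Z,V_\lambda\rangle$ lies in $\langle Z,\nabla_\lambda\rangle$ if and only if $g_\lambda(u)\in\OO v_\lambda$ for all $g\in\Hom(Z,P_\lambda)$.
\end{itemize}
For $f:P_\lambda\to Z$ and $g:Z\to P_\lambda$ we may regard $g_\lambda f_\lambda$ as a scalar. Theorem~\ref{thm_selfdual} and (\ref{eq_tau}) give
\begin{equation}\label{eq_key}
\tau(\Phi_I(gf))+h_\lambda^{-1}g_\lambda f_\lambda=\tau_d(gf)\in\OO .
\end{equation}
So $\tau(\Phi_I(gf))$ is integral for all $g$ if and only if $f_\lambda(v_\lambda)\in\langle Z,h_\lambda\nabla_\lambda\rangle$. By (c) we may identify $Y^\lambda$ with $\Phi_IP_\lambda$,
and by (b) all morphisms between $Y^\lambda$ and $\Phi_IZ$ come from $\cP_d$. Hence sending $f_\lambda(v_\lambda)$ to the class of $\Phi_If$ defines a surjection
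\begin{equation}\label{eq_varpi}
\varpi:\langle Z,\Delta_\lambda\rangle\to\Gamma_\lambda(\Phi_IZ)\quad\text{with kernel }\langle Z,h_\lambda\nabla_\lambda\rangle ,
\end{equation}
which is natural in $Z\in\cP_d$.

\emph{Definition of $\Phi_{I^+}$, and (a).} Let $Z\in\cP_n$ with $n=d+pk$. Applying $\varpi$ to $D^k_mZ$ and using (a), we get surjections
\[
\pi:\ Z_\lambda(m)=\langle D^k_mZ,\Delta_\lambda\rangle\to\Gamma_\lambda(\partial^k_m\Phi_IZ)=(G_\lambda\Phi_IZ)(m).
\]
The naturality of $\varpi$ shows that $\pi$ is $\cT_k$-linear and natural in $Z$. So $\Phi_{I^+}Z:=(\Phi_IZ,Z_\lambda,\pi)$ defines a functor.
Naturality of $\varpi$ with respect to the inclusion $D^{k-j}_lD^j_mZ\to D^k_{l+m}Z$ gives (a) for $I^+$. By (\ref{eq_varpi}), $\pi$ is identified with the canonical map
\begin{equation}\label{eq_pi}
\langle Z,\Delta_\lambda\otimes\cT_k(-,m)^F\rangle\to\langle Z,Q_\lambda\otimes\cT_k(-,m)^F\rangle .
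\end{equation}

\emph{Proof of (b).} By additivity it suffices to lift a morphism $x$ from $\Phi_{I^+}\cT_n(b,-)$ to $\Phi_{I^+}\cT_n(a,-)$. Since $\Phi_I$ is full, we may assume that $x$ vanishes on $I$.
Then (\ref{eq_morph}) and (\ref{eq_pi}) say that $x_\lambda$ maps $\Delta_\lambda(b)\otimes\cT_k(b,-)$ into $h_\lambda\nabla_\lambda(a)\otimes\cT_k(a,-)$. That is,
\[
x_\lambda\in\Hom_\OO(\Delta_\lambda(b),h_\lambda\nabla_\lambda(a))\otimes\cT_k(a,b).
\]
Theorem~\ref{thm_section} provides the lift.

\emph{Proof of (c).} Take $Z=P_\nu$. A surjection from a projective right $\cT_k$-module is a projective cover if and only if it becomes injective under $\langle-,L_\gamma\rangle$ for all partitions $\gamma$ of $k$.
Under this functor, (\ref{eq_pi}) becomes
\[
\langle P_\nu,\Delta_\lambda\otimes L_\gamma^F\rangle\to\langle P_\nu,Q_\lambda\otimes L_\gamma^F\rangle ,
\]
which has kernel $\langle P_\nu,U_\lambda\otimes L_\gamma^F\rangle$. By Lemmas~\ref{lemma_U} and~\ref{lemma_simple}(i), this kernel is one-dimensional if
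$(\lambda,\gamma)=(\nu^\flat,\gamma(\nu))$, and zero otherwise.

If $\lambda\neq\nu^\flat$, then $\pi$ is therefore a projective cover. By uniqueness of projective covers, the isomorphism $\Phi_IP_\nu\cong Y^\nu$ extends to $I^+$.
If $\lambda=\nu^\flat$, then $\Phi_IP_\nu\cong Y^\nu$ is zero on $I$, so the target of $\pi$ is zero. Hence $\langle(P_\nu)_\lambda,L_\gamma\rangle$ is one-dimensional for $\gamma=\gamma(\nu)$ and
zero for all other $\gamma$. This means that $(P_\nu)_\lambda\cong P_{\gamma(\nu)}$, as required.
\end{proof}

\begin{lemma}\label{lemma_core}
The stalk $Y^\nu_\lambda$ is zero unless $\lambda$ and $\nu$ have the same $p$-core.
\end{lemma}
\begin{proof}
Write $\nu=\rho+p\gamma$ with $\rho$ restricted. Corresponding parts of $\nu$ and $\rho$ are congruent modulo $p$, so their cores agree.
The cores of $\rho$ and $\nu^\flat$ agree because $D^{\nu^\flat}$ is a composition factor of $S^\rho$.
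Now use induction along $\prec$. If the cores of $\lambda$ and $\nu$ differ, then $\lambda\neq\nu^\flat$. Moreover, there is no $\eta\prec\lambda$ at which both $Y^\lambda$ and a shift of $Y^\nu$ have a non-zero stalk.
So $G_\lambda Y^\nu=0$, and its projective cover is zero.
\end{proof}

\section{Blocks of Symmetric Groups}

Let $B$ be the block of $\OO\Sym_n$ with core $\kappa$ and weight $w$. For each $p$-regular $\mu$ in $B$ put
\[
X^\mu:=Y^{(\mu^M)^\top},\qquad\text{and let }X:=\bigoplus_\mu X^\mu .
\]
Thus $X^\mu$ is the system that starts with the stalk $\OO$ at $\mu$. Its non-zero stalks are free $\OO$-modules, located at partitions in $B$.
By Lemma~\ref{lemma_core}, it is obtained by running Construction~\ref{constr} on the partitions of core $\kappa$ and weight at most $w$ only.
We now choose coordinates.

\begin{construction}\label{constr_coord}
Go through the partitions $\lambda$ in $B$ in lexicographically decreasing order. At $\lambda$, consider all systems on $\{\eta\mid\eta\prec\lambda\}$.
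For each $p$-regular $\mu\neq\lambda$ in $B$, bring the Gram matrix of the pairing
\[
\Hom(X^\mu,Y^\lambda)\times\Hom(Y^\lambda,X^\mu)\to K,\qquad(g,f)\mapsto\tau(gf)
\]
into Smith normal form. Let $R_{\lambda\mu}$ index its non-integral elementary divisors. We obtain integers $a_s>0$ and morphisms $f_s$, $g_s$ for $s\in R_{\lambda\mu}$ such that
\begin{equation}\label{eq_smith}
\Gamma_\lambda(X^\mu)=\bigoplus_s(\OO/p^{a_s}\OO)\,\overline{f_s},\qquad
\tau(g_sf_t)\equiv\delta_{st}\,p^{-a_s}\pmod{\OO}.
\end{equation}
As projective cover we take $X^\mu_\lambda=\OO^{R_{\lambda\mu}}$, with $\pi$ sending the standard basis to the $\overline{f_s}$.
If $\lambda$ is $p$-regular, let $R_{\lambda\lambda}$ consist of a single index $s$, with $a_s=0$ and $f_s=g_s=0$.

Let $R_\lambda$ be the disjoint union of the $R_{\lambda\mu}$, so that $X_\lambda=\OO^{R_\lambda}$. Regard the $f_s$ and $g_s$ as morphisms to and from $X$.
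For $s,t\in R_\lambda$ and $\eta>\lambda$ in $B$ put
\[
C^{\lambda\eta}_{st}:=\frac{p^{a_s}}{h_\eta}\,(f_t)_\eta\,(g_s)_\eta\ \in K^{R_\eta\times R_\eta}.
\]
Finally, let $\eps^\lambda_{st}$ be the matrix units of the algebra $\bigoplus_{\lambda\text{ in }B}K^{R_\lambda\times R_\lambda}$.
\end{construction}

\begin{theorem}\label{thm_main}
Let $p$ be any prime and $B$ any block of $\Z_p\Sym_n$. Let $\Lambda$ be the set of all tuples of matrices
$x=(x_\lambda)\in\bigoplus_{\lambda\text{ in }B}\OO^{R_\lambda\times R_\lambda}$ which satisfy
\begin{equation}\label{eq_ties}
(x_\lambda)_{st}\equiv\sum_{\eta>\lambda}\Tr\big(C^{\lambda\eta}_{st}x_\eta\big)\pmod{p^{a_s}\OO}
\qquad\text{for all $\lambda$ in $B$ and all }s,t\in R_\lambda .
\end{equation}
\begin{enumerate}
\item[(i)] $\Lambda$ is a basic order of $B$. Its component $\lambda$ belongs to $S^\lambda_K$, and
\[
e_\mu:=\sum_\lambda\sum_{s\in R_{\lambda\mu}}\eps^\lambda_{ss}
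\]
is a primitive idempotent belonging to $D^\mu$.
\item[(ii)] For $\lambda$ in $B$ and $s,t\in R_\lambda$ define an element $x=x^\lambda_{st}$ as follows. Put $x_\eta:=0$ for $\eta>\lambda$ and
$x_\lambda:=p^{a_s}\eps^\lambda_{st}$. For $\eta<\lambda$, in decreasing order, put
\[
(x_\eta)_{uv}:=\sum_{\zeta>\eta}\Tr\big(C^{\eta\zeta}_{uv}x_\zeta\big)\qquad(u,v\in R_\eta).
\]
Then the $x^\lambda_{st}$ form an $\OO$-basis of $\Lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) For the $p$-regular $\mu$ in $B$, choose orthogonal primitive idempotents $i_\mu\in\OO\Sym_n=\xi\cT_n(n,n)\xi$ belonging to $D^\mu$, and let $i$ be their sum.
By Remark~\ref{facts_schur}(iv) we have $i_\mu\cT_n(n,-)\cong P_{(\mu^M)^\top}$. Theorem~\ref{thm_systems} gives
\[
i\,\OO\Sym_n\,i=i\,\cT_n(n,n)\,i\cong\End(X).
\]
The left side is a basic order of $B$. The isomorphism sends $i_\mu$ to the projection onto $X^\mu$, which is $e_\mu$, and it identifies $iS^\lambda_K$ with $K\otimes X_\lambda$.

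It remains to show that (\ref{eq_morph}) is equivalent to (\ref{eq_ties}). Let $x$ be an endomorphism of $X$ on $\{\eta\mid\eta\prec\lambda\}$.
By (\ref{eq_smith}), the class of any $f:Y^\lambda\to X$ in $\Gamma_\lambda(X)$ is $\sum_sp^{a_s}\tau(g_sf)\overline{f_s}$, and these coefficients lie in $\OO$.
Taking $f=xf_t$, we see that (\ref{eq_morph}) holds if and only if
\[
(x_\lambda)_{st}\equiv p^{a_s}\tau(g_sxf_t)\pmod{p^{a_s}\OO}\qquad\text{for all }s,t\in R_\lambda .
\]
All non-zero stalks of $X$ are at partitions in $B$, and these have depth zero. Therefore
\[
p^{a_s}\tau(g_sxf_t)=p^{a_s}\sum_{\eta>\lambda}h_\eta^{-1}\Tr\big((g_s)_\eta x_\eta(f_t)_\eta\big)=\sum_{\eta>\lambda}\Tr\big(C^{\lambda\eta}_{st}x_\eta\big).
\]

(ii) We have just seen that the right side of (\ref{eq_ties}) is integral whenever the greater components satisfy their congruences.
By induction each $x^\lambda_{st}$ is integral and lies in $\Lambda$. If $x\in\Lambda$ has no components $\eta>\lambda$, then (\ref{eq_ties}) says that
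$x_\lambda$ lies in the $\OO$-span of the $p^{a_s}\eps^\lambda_{st}$. So the $x^\lambda_{st}$ form a basis, by triangularity.
\end{proof}

\begin{remark}
The congruence (\ref{eq_ties}) is the relation (\ref{eq_key}), solved for its last term. If only one earlier component $\eta$ contributes to (\ref{eq_key}),
the two terms are linked by the factor $-h_\lambda/h_\eta=-\dim S^\eta/\dim S^\lambda$. Factors of this form are the coefficients in the defect two generators of \cite{Eisele}.
For $w=3$ and $p\geq5$ each $R_{\lambda\mu}$ has at most one element, by \cite{Fayers} and the next corollary. So in that case, too, each $e_\mu\Lambda e_\nu$ is a lattice of tuples of scalars.
\end{remark}

Let $S=S^\lambda_\OO$, and let $S^\sharp$ be its dual with respect to the standard bilinear form. The $j$-th Jantzen--Schaper layer of $S/pS$ is
$\overline S(j)/\overline S(j+1)$, where $\overline S(j)=((S\cap p^jS^\sharp)+pS)/pS$.

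\begin{corollary}\label{cor_decomp}
We have $[S^\lambda:D^\mu]=|R_{\lambda\mu}|$. The multiplicity of $D^\mu$ in the $j$-th Jantzen--Schaper layer of $S^\lambda$ is the number of $s\in R_{\lambda\mu}$ with $a_s=j$.
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm_main}(i). Consider the $\lambda$-components of those elements of $\OO\Sym_n$ which annihilate $S^\eta$ for all $\eta>\lambda$.
By Theorem~\ref{thm_section} they form $\Hom_\OO(\xi\Delta_\lambda(n),h_\lambda\xi\nabla_\lambda(n))$. By Remark~\ref{facts_sym}(ii) they form $\Hom_\OO(S^\sharp,S)$.
So the two pairs of lattices agree up to a common scalar, and (\ref{eq_varpi}) gives $\Gamma_\lambda(X^\mu)\cong i_\mu S^\sharp/i_\mu S$.
Thus the $p^{a_s}$ with $s\in R_{\lambda\mu}$ are the elementary divisors of $i_\mu S$ in $i_\mu S^\sharp$. Hence $\dim i_\mu\overline S(j)$ is the number of $s$ with $a_s\geq j$.
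\end{proof}

\begin{corollary}
Let $Y$ be the direct sum of the $Y^\nu$ over all partitions $\nu$ in $B$. The image of $\End(Y)$ in $\bigoplus_{\lambda\text{ in }B}\End_\OO(Y_\lambda)$ is a basic order of the direct factor
of the Schur algebra $\cS_n(n,n)$ belonging to the core $\kappa$.
\end{corollary}
\begin{proof}
The surjection $\cT_n\to\cS_n$ is the projection to the components $\lambda$ with $|\lambda|=n$. By Lemma~\ref{lemma_simple}(i) it induces a bijection on indecomposable projectives.
Now apply Theorem~\ref{thm_systems} and Lemma~\ref{lemma_core}.
\end{proof}

\begin{corollary}\label{cor_finite}
Put $\delta=\nu_p((pw)!)$. List the partitions of core $\kappa$ and weight at most $w$ in the order $\prec$. For each $\nu$ in the list, record its weight, the position of $\nu^\flat$ in the list,
the partition $\gamma(\nu)$, and the class of $h_\nu^{-1}$ in $p^{-\delta}\OO/p^{\delta}\OO$. Then $\Lambda$ can be constructed from this record alone.
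In particular, blocks with the same record are Morita equivalent over $\Z_p$. For given $p$ and $w$ there are only finitely many records.
\end{corollary}
\begin{proof}
The number $\delta$ is the defect of a block of weight $w$, so $\nu_p(h_\nu)\leq\delta$ for all $\nu$ in the list. The hook products enter Construction~\ref{constr} only through the values of $\tau$ modulo $\OO$.
For $k\leq w$, each denominator in $t_k$ divides the order of a subgroup $\prod_j(\Z/p^{j+1}\Z)\wr\Sym_{|\alpha^j|}$ of $\Sym_{pk}$. So $t_k$ takes values in $p^{-\delta}\OO$, and only the class of $h_\nu^{-1}$
modulo $p^\delta\OO$ matters. The length of the list is the number of $p$-tuples of partitions of total size at most $w$.
\end{proof}

The last statement recovers Scopes' theorem \cite{Scopes} that the blocks of a given weight fall into finitely many Morita classes.
We close with a small block of non-abelian defect, for which the outcome can be compared with \cite{Kuenzer}.

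\begin{example}
Let $p=2$, $\kappa=\emptyset$ and $w=2$, so that $B=\Z_2\Sym_4$. The input is
\[
\begin{array}{c|c|cc|ccccc}
\nu&\emptyset&(2)&(1^2)&(4)&(3,1)&(2^2)&(2,1^2)&(1^4)\\\hline
h_\nu&1&2&2&24&8&12&8&24\\
\nu^\flat&\emptyset&\emptyset&(2)&\emptyset&(2)&\emptyset&(3,1)&(4)\\
\gamma(\nu)&\emptyset&(1)&\emptyset&(2)&(1)&(1^2)&\emptyset&\emptyset
\end{array}
\]
Modules for $\cT_1$ are $\OO$-modules, and $t_1=\frac12\Tr$. For $\cT_2$, the homomorphisms $P_{(2)}\to P_{(1^2)}$ and $P_{(1^2)}\to P_{(2)}$ each form a free module of rank one.
Under $\partial^1_1$ the generators become $(1,1)^\top:\OO\to\OO^2$ and $(1,1):\OO^2\to\OO$, and $t_2$ takes the value $\frac14$ on their composite.
The first three steps give the following stalks at $\emptyset$, $(2)$, $(1^2)$:
\[
Y^{(4)}:\ P_{(2)},\,\OO,\,0\qquad\quad Y^{(3,1)}:\ 0,\,\OO,\,\OO\qquad\quad Y^{(2^2)}:\ P_{(1^2)},\,\OO^2,\,0 .
\]
The next table lists the glue modules needed in the following three steps. The morphisms $f:Y^\lambda\to Z$ and $g:Z\to Y^\lambda$ are written as tuples of their matrix entries, in the order $\prec$.
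\[
\begin{array}{cc|l|l|l|c}
\lambda&Z&f&g&\tau(gf)&\Gamma_\lambda(Z)\\\hline
(4)&Y^{(3,1)}&u&2u'&uu'/2&\Z/2\\
(4)&Y^{(2^2)}&(r,u,v),\ r\equiv u\equiv v\ (2)&\text{likewise}&(rr'+uu'+vv')/4&\Z/4\\
(3,1)&Y^{(2^2)}&(2u,2v,2r),\ r\equiv u+v\ (2)&(u',v',r'),\ r'\equiv u'+v'\ (2)&\frac{uu'+vv'}2+\frac{rr'}{12}&\Z/4\\
(3,1)&X^{(4)}&u&2u'&uu'/12&\Z/4\\
(2^2)&X^{(4)}&(u,v),\ v\equiv2u\ (4)&(4u',v'),\ v'\equiv2u'\ (4)&\frac{uu'}6+\frac{vv'}8&0\\
(2^2)&X^{(3,1)}&u&4u'&uu'/2&\Z/2
\end{array}
\]
In the last two steps we have $Y^{(2,1^2)}=X^{(3,1)}$ and $Y^{(1^4)}=X^{(4)}$. The glue modules of $X^{(4)}$ and $X^{(3,1)}$ are $\Z/2$ and $\Z/8$ at $(2,1^2)$, and they are $\Z/8$ and $0$ at $(1^4)$.
Theorem~\ref{thm_main} now says that $\Lambda$ consists of the integral tuples
\[
\left(x,\ \begin{pmatrix}a&b\\c&d\end{pmatrix},\ z,\ \begin{pmatrix}a'&b'\\c'&d'\end{pmatrix},\ y\right)
\]
which satisfy
\begin{gather*}
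a\equiv x\ (4),\qquad b\equiv0\ (4),\qquad z\equiv d\ (2),\qquad a'\equiv a\ (2),\qquad b'\equiv b/4\ (2),\\
c'\equiv4c\ (8),\qquad d'\equiv2z-d\ (8),\qquad y\equiv-x-3a-3a'\ (8).
\end{gather*}
Its index in the maximal order is $2^{16}$. This is the square root of the $2$-part of $\prod_\lambda h_\lambda^{|R_\lambda|^2}$, as self-duality requires.
\end{example}

\end{document}
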